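\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sn}{\mathfrak S_n}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Link}{Link}
\newcommand{\heading}[1]{\par\smallskip\noindent\textbf{#1}\enspace}
\setlist[enumerate]{topsep=4pt,itemsep=3pt,parsep=0pt,leftmargin=*}
\title{Shellsort with $n\log^2 n/(\log\log n)^{\Theta(1)}$ Worst-Case Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We give a gap sequence with which Shellsort sorts every array of $n$ keys in at most $n\log^2 n/(\log\log n)^{1/3-o(1)}$ comparisons. This improves Pratt's bound $O(n\log^2 n)$ from 1971. With the lower bound of Plaxton, Poonen, and Suel, it shows that the optimal worst-case cost of Shellsort is $n\log^2 n/(\log\log n)^{\Theta(1)}$. Every pass is an ordinary insertion pass. The gaps depend only on $n$ and, as the lower bound permits, are not used in decreasing order.
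\end{abstract}

\section{Introduction}
A run of Shellsort is specified by a list of positive integers, its \emph{gaps}~\cite{shell,knuth}. The pass with gap $h$ splits the positions into their residue classes modulo $h$, called \emph{$h$-chains}, and runs insertion sort on each chain. Any list that ends in $1$ gives a correct sorting algorithm, and we call such a list a \emph{gap sequence}. Du and Wan~\cite{duwan}, and independently Pang~\cite{pang}, recently settled the average case: a suitable sequence makes $O(n\log n)$ comparisons on a random permutation.

How few comparisons can a gap sequence guarantee on \emph{every} input? Pratt~\cite{pratt} proved that the gaps $2^i3^j$ need $O(n\log^2n)$. Plaxton, Poonen, and Suel~\cite{pps,poonen,ps} proved that every gap sequence, monotone or not, needs $\Omega(n\log^2n/(\log\log n)^2)$. Sedgewick's survey~\cite{sedsurvey} leaves the distance between these bounds as an open problem, and recent work still quotes both as the best known~\cite{zhaoni,pang}. In particular, the denominator of the lower bound might have been an artifact of its proofs. We show that a power of $\log\log n$ can in fact be saved.

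Let $C(H,A)$ count all key comparisons, successful or not, that the gap sequence $H$ makes on the permutation $A\in\Sn$. Logarithms have base $2$.

\begin{theorem}\label{thm:main}
For every $n$ there is a gap sequence $H_n$ such that, as $n\to\infty$,
\[
 \max_{A\in\Sn}C(H_n,A)
 =O\!\left(n\log^2 n\cdot\frac{(\log\log\log n)^{4/3}}{(\log\log n)^{1/3}}\right).
\]
\end{theorem}

Theorem~\ref{thm:main} and the lower bound above determine the worst-case complexity up to the exponent of $\log\log n$.

\begin{corollary}\label{cor:order}
$\displaystyle\min_H\max_{A\in\Sn}C(H,A)=\frac{n\log^2n}{(\log\log n)^{e(n)}}$, where $\frac13-o(1)\le e(n)\le2+o(1)$.
\end{corollary}

We do not determine the exponent, and the constants are far too large for practical use. The proof also relies on the freedom to use a larger gap after a smaller one. It gives no bound for strictly decreasing sequences.

The sequence is explicit apart from a short list of multipliers. This list can be drawn at random and then checked.

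\begin{theorem}[Sequence construction]\label{thm:construct}
There is a randomized algorithm that, given $n$, always outputs a sequence satisfying Theorem~\ref{thm:main}. It uses $O(n\log n)$ expected arithmetic operations on $O(\log n)$-bit integers.
\end{theorem}

\subsection{Gap Schedule}\label{sec:schedule}
Appending large keys in increasing order does not affect the comparisons among the original keys. We may therefore assume $n=2^\nu$. We also assume that $n$ exceeds an absolute constant, below which the single gap $1$ suffices. Set
\[
 \lambda\triangleq\log\nu,\qquad
 t\triangleq\bigl\lceil(\lambda\log^2\lambda)^{1/3}\bigr\rceil,\qquad
 q\triangleq\Bigl\lfloor\frac{\lambda}{12800\,t}\Bigr\rfloor,\qquad
 K\triangleq4^t,\qquad B\triangleq2^q .
\]
For $R\ge2$, the \emph{guarded pass} $[h;R]$ consists of the passes with gaps $2^i3^jh$, $0\le i,j\le\lceil\log R\rceil$, in decreasing order. Its last gap is $h$. Gaps of size $n$ or more do nothing and may be deleted. Given a scale $s$ and an integer $0\le c<s$, we write $\Link(c;R)$ for $[s+c;R]$ followed by $[2s-c;R]$.

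For $\xi\in\{1/n,\ldots,(n-1)/n\}$, let $\ell(\xi)$ be the least $\ell\ge1$ with $B^\ell\xi\in\Z$. Call the integers $u_1,\ldots,u_{16q}$ \emph{spread} if every such $\xi$ satisfies
\begin{equation}\label{eq:spread}
 \#\bigl\{(k,j):0\le k<\ell(\xi),\ 1\le j\le16q,\ \cos(2\pi\xi B^ku_j)\le0\bigr\}\ge4q\,\ell(\xi).
\end{equation}
Section~\ref{sec:construct} shows that spread multipliers exist. Fix such a list.

We run one \emph{stage} for each scale $s=n,\,n/2^t,\,n/2^{2t},\ldots$ with $\log s\ge\nu^{2/3}$. At scale $s$, put $W\triangleq\lceil(\log s)/q\rceil$ and $d_i\triangleq\min\{B^i,s\}$, so that $1=d_0\mid d_1\mid\cdots\mid d_W=s$. The stage has two steps.
\begin{enumerate}
\item \textbf{Preparation.} Perform $[s;K]$, and then $\Link(d_i;K)$ for $0\le i<W$.
\item \textbf{Merging.} For $i=W-1,\ldots,0$ in this order, perform \emph{round $i$}. It consists of $\Link(d_iu_j\bmod s;\lambda)$ for $1\le j\le16q$.
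\end{enumerate}
On reaching the first scale with $\log s<\nu^{2/3}$, finish with $[1;Ks]$.

\subsection{Technical Overview}\label{sec:overview}
Pratt's sequence spends $\Theta(\log n)$ passes each time the scale is halved. One of our stages divides the scale by $2^t$ and has only $O(\log n\cdot\log^2\lambda)$ passes. Some of these passes can be expensive. We prove that on every input their average cost is $O(n)$.

\heading{Potential and comparison cost.}
A stage begins with root mean square displacement at most $Ks$. A guarded pass $[h;R]$ costs $O(n\log^2R)$ if keys are on average within $Rh$ of their targets (Lemma~\ref{lem:guard}). Preparation can afford the guard $K$ because it has only $W$ links. Merging has $16qW$ links, so it must manage with the much smaller guard $\lambda$.

\heading{Progress from merging.}
All gaps in round $i$ are multiples of $d_i$. A spectral estimate shows that this round leaves every $d_i$-chain sorted up to displacement $O(s\sqrt\lambda)$ (Lemma~\ref{lem:round}). The case $i=0$ gives the entry condition for the next stage. Thus round $i-1$ approximately merges at most $B$ nearly sorted $d_i$-chains into one $d_{i-1}$-chain. It is cheap unless these chains are badly misaligned.

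\heading{Misalignment as a martingale.}
Let $F_x(T)$ count the keys below $T$ at positions congruent to $x$ modulo $s$. Revealing the base-$B$ digits of a random $x$ turns $F_x$ into a martingale of monotone functions. Misalignment in one round is a large jump of this martingale in the supremum norm. For a fixed $T$, orthogonality makes large jumps rare. The difficulty is that the relevant $T$ may change at every step, as in a binary search.

\heading{Why preparation makes jumps rare.}
After preparation, changing one digit of $x$ by one changes $F_x$ by at most $2$. Proposition~\ref{prop:jumps}, the main new ingredient, says that this Lipschitz condition rules out frequent jumps. Frequent jumps would give paths in the grid of digits along which an interval of ranks goes from heavy to light. Intervals of intermediate weight cannot persist in large numbers, because the total weight is bounded. So, after more digits are revealed, the midpoint of such a path becomes heavy or light, and one half of the path can be discarded. After $O(q)$ halvings a single edge remains, which contradicts the Lipschitz condition. Each halving multiplies the number of digits used by $K^{O(1)}$. We therefore need $tq=O(\lambda)$, while preparation is cheap only if $q$ is roughly $t^2$ or more. These two constraints give the exponent $1/3$.

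\subsection{Related Work}\label{sec:related}
\heading{Worst-case bounds.}
After Pratt, upper bounds improved for sequences with few gaps. Sedgewick~\cite{sed86} reached $O(n^{4/3})$, and Incerpi and Sedgewick~\cite{is} reached $n^{1+O(1/\sqrt{\log n})}$, both with $O(\log n)$ passes. Poonen~\cite{poonen} showed that $p$ passes force cost $n^{1+\Omega(1/\sqrt p)}$. Cypher~\cite{cypher} proved the lower bound $\Omega(n\log^2n/\log\log n)$ for Shellsort networks with decreasing gaps. Zang~\cite{zang} and Zhao and Ni~\cite{zhaoni} use Fourier characters to obtain lower bounds from the arithmetic of the gaps. The classical upper bounds treat each pass separately, using the distances that earlier gaps have sorted. Our bound is amortized over a stage.

\heading{Average-case bounds and variants.}
Jiang, Li, and Vit\'anyi~\cite{jlv} showed that an $O(n\log n)$ average requires $\Theta(\log n)$ passes, and \cite{duwan,pang} attain this average with random gaps. There the input is fixed before the gaps are drawn, whereas here it may depend on them. Goodrich's Zig-zag sort~\cite{goodrich} has worst-case cost $O(n\log n)$, but it uses halvers in place of insertion passes.

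\heading{Ideas used here.}
The guards are truncated copies of Pratt's sequence. From Du and Wan~\cite{duwan} we take the quadratic potential, its invariant across scales, and the charging argument in Lemma~\ref{lem:cost}, which is a form of the Diaconis--Graham inequality~\cite{dg}. Pang~\cite{pang} also describes each rank threshold by chain counts, derives a slope bound for these counts from a neighboring gap, and applies Fourier analysis. Our multipliers combine the random Cayley graph argument of Alon and Roichman~\cite{ar} with a distance condition like that of tree codes~\cite{schulman}.

\section{Analysis of the Gap Sequence}\label{sec:analysis}
This section proves Theorem~\ref{thm:main} from Proposition~\ref{prop:jumps}, whose proof is in Section~\ref{sec:jumps}. Positions and keys both range over $\{0,\ldots,n-1\}$. Let $\pos(T)$ be the current position of the key $T$. Let $\pos_d(T)$ be the position it would have after a $d$-pass, so that $\pos_1(T)=T$. Define
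\[
 \Delta_d\triangleq\sum_T|\pos(T)-\pos_d(T)|,\qquad
 Q_d\triangleq\sum_T(\pos(T)-\pos_d(T))^2 .
\]
By Cauchy--Schwarz, $\Delta_d\le\sqrt{nQ_d}$. An array is \emph{$h$-sorted} if all its $h$-chains are increasing. We use throughout the classical fact that an $h$-sorted array stays $h$-sorted under every later pass; see \cite[Sec.~5.2.1]{knuth} or \cite[Lemma~2.2]{duwan}.

\subsection{Properties of the Potentials and Guarded Passes}
\begin{lemma}\label{lem:cost}
If $d\mid h$, then an $h$-pass leaves $\pos_d$ unchanged, increases neither $\Delta_d$ nor $Q_d$, and makes at most $n+2\Delta_d/h$ comparisons.
\end{lemma}
\begin{proof}
Each exchange swaps two keys of one $d$-chain, so $\pos_d$ does not change. Before the swap, the positions of these two keys and their values of $\pos_d$ are in opposite orders. Hence the swap does not increase $\sum_T\varphi(\pos(T)-\pos_d(T))$ for any convex $\varphi$.

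The number of comparisons is at most $n$ plus the number of inverted pairs within $h$-chains. Put $\delta(T)\triangleq\pos_d(T)-\pos(T)$. If such a pair has $T$ at distance $g$ to the left of $T'$, then $\delta(T)-\delta(T')>g$. Assign the pair to $T$ if $\delta(T)\ge g/2$. Otherwise $\delta(T')<-g/2$, and we assign it to $T'$. The partners in the pairs assigned to any key $T$ all lie on one side of it, at multiples of $h$ not exceeding $2|\delta(T)|$. So $T$ receives at most $2|\delta(T)|/h$ pairs.
\end{proof}

\begin{lemma}\label{lem:guard}
If $d\mid h$, then $[h;R]$ makes at most $O(n\log^2R)+7\Delta_d/(Rh)$ comparisons, where $\Delta_d$ is measured at its start.
\end{lemma}
\begin{proof}
Let $\kappa\triangleq\lceil\log R\rceil$ and consider the gap $g=2^i3^jh$. If $i,j<\kappa$, the array is already $2g$-sorted and $3g$-sorted. Every integer above $1$ is a sum of twos and threes, so only neighbors in a $g$-chain can be inverted. The pass then costs at most $2n$. To the other gaps we apply Lemma~\ref{lem:cost}. Their reciprocals sum to at most $(\frac32\cdot2^{-\kappa}+2\cdot3^{-\kappa})/h\le7/(2Rh)$.
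\end{proof}

Fix a scale $s$. We call the $s$-chain with residue $x$ \emph{list $x$}. For $T\in\Z$, let $F_x(T)$ be the number of keys smaller than $T$ in list $x$. Subscripts are read modulo $s$.

\begin{lemma}\label{lem:link}
At all times after $\Link(c;R)$, we have $|F_x(T)-F_{x+c}(T)|\le2$ for all $x$ and $T$.
\end{lemma}
\begin{proof}
The array is $(s+c)$-sorted. If a position $p\ge2s$ of list $x+c$ holds a key below $T$, then so does the position $p-s-c$ of list $x$. A list has at most two positions below $2s$, so $F_x(T)\ge F_{x+c}(T)-2$. The gap $2s-c$ gives the reverse inequality in the same way.
\end{proof}

\begin{lemma}\label{lem:variance}
Suppose the array is $s$-sorted, and let $d\mid s$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If, for all $r$ and $T$, the variance of $F_x(T)$ over the lists $x\equiv r\pmod d$ is at most $\sigma^2$, then $Q_d\le4ns^2(\sigma^2+1)$.
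\item With the variance taken over all lists, $\sum_{T\in\Z}\Var_xF_x(T)\le4Q_1/s^2+4n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Number the entries of one $d$-chain by $0\le j<n/d$, and let $\pi(j)$ be the rank of entry $j$ within the chain, counted from $0$. Say that $j$ is \emph{misplaced at $k$} if exactly one of $j<k$ and $\pi(j)<k$ holds. Summing odd numbers gives
\begin{equation}\label{eq:layers}
 \sum_j(\pi(j)-j)^2=\sum_{k=1}^{n/d}\ \sum_{j\text{ misplaced at }k}2\,\bigl|j-k+\tfrac12\bigr| .
\end{equation}
The chain consists of $w\triangleq s/d$ interleaved lists. Fix $k$, and choose $T$ so that exactly $k$ keys of the chain are below $T$. The mean of $F_x(T)$ over these lists is $k/w$. Put $f_x\triangleq|F_x(T)-k/w|$.

In list $x$, the entries with $\pi(j)<k$ form an initial segment of length $F_x(T)$. Those with $j<k$ form an initial segment of length $\lfloor k/w\rfloor$ or $\lceil k/w\rceil$. So the number $e_x$ of misplaced entries satisfies $|e_x-f_x|\le1$. They lie on one side of $k-\frac12$, and the $u$-th of them is at distance between $(u-1)w$ and $uw$ from it. Their contribution to~\eqref{eq:layers} is therefore between $we_x(e_x-1)$ and $we_x(e_x+1)$. Since $e_x$ is a nonnegative integer,
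\[
 e_x(e_x-1)\ge\tfrac14(e_x+1)^2-1\ge\tfrac14f_x^2-1,\qquad
 e_x(e_x+1)\le(f_x+1)(f_x+2)\le4(f_x^2+1).
\]
Now $Q_d$ is $d^2$ times the sum of~\eqref{eq:layers} over all $d$-chains, and there are $n$ choices of a chain and a value of $k$. The upper estimate gives $Q_d\le d^2\cdot n\cdot4w^2(\sigma^2+1)$, which is (i). For $d=1$, the lower estimate gives $Q_1\ge s^2\sum_{T=1}^n(\frac14\Var_xF_x(T)-1)$. The variance vanishes for all other $T$, so (ii) follows.
\end{proof}

\begin{lemma}\label{lem:round}
At the end of round $i$, we have $Q_{d_i}\le40\lambda ns^2$.
\end{lemma}
\begin{proof}
Fix $r$ and $T$, and put $f(y)\triangleq F_{r+d_iy}(T)$ for $y$ modulo $s/d_i$. Rounds $W-1,\ldots,i$ are complete. By Lemma~\ref{lem:link}, $|f(y+B^ku_j)-f(y)|\le2$ for $0\le k<W-i$ and all $j$. Write $f(y)=\sum_\xi\hat f(\xi)\exp(2\pi\mathrm i\xi y)$, where $\xi$ runs over the multiples of $d_i/s$ in $[0,1)$. Parseval's identity gives
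\[
 \sum_{\xi\ne0}|\hat f(\xi)|^2\bigl(2-2\cos(2\pi\xi B^ku_j)\bigr)\le4 .
\]
Multiply by $1/(16q(k+1))$ and sum over $k$ and $j$. The right side becomes at most $4(1+\ln W)\le4\lambda$, as $W\le2^\lambda$. Every $\xi\ne0$ in the sum has $\ell(\xi)\le W-i$. By~\eqref{eq:spread}, its coefficient on the left is at least $4q\ell(\xi)\cdot2/(16q\ell(\xi))=\frac12$. Hence $\Var f\le8\lambda$, and Lemma~\ref{lem:variance}(i) applies.
\end{proof}

\subsection{Misalignment Between Consecutive Moduli}
A \emph{grid} is a product of $W$ finite intervals of integers. Two points, or two prefixes of equal length, are \emph{adjacent} if they differ by $1$ in one coordinate and agree in the others. We write $x|i$ for the first $i$ coordinates of $x$.

\begin{proposition}[Few large jumps]\label{prop:jumps}
Let $N,B,W$ be integers with
\[
 2^{16}\le N\le B\le2^N,\qquad N^{400\log B}\le W\le2^N .
\]
Consider a grid with $W$ coordinates, each taking at most $B$ values. Suppose each point $x$ carries a nonnegative measure $\mu_x$ of total mass at most $N$ on a fixed finite interval of integers. Suppose also that $|\mu_x(I)-\mu_y(I)|\le1$ for all adjacent $x,y$ and all intervals $I$. For a prefix $z$, let $\mu_z$ be the average of $\mu_x$ over the points extending $z$. Then, for independent uniform $x$ and $i\in\{1,\ldots,W\}$,
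\[
 \Pr\Bigl[\max_T\bigl|(\mu_{x|i}-\mu_{x|(i-1)})\bigl((-\infty,T)\bigr)\bigr|>15\log B\Bigr]\le\frac1N .
\]
\end{proposition}

We apply it with $N\triangleq K^8=2^{16t}$. For large $n$ we have $16t\le q\le\lambda\le N$. In every stage,
\[
 N^{400q}=2^{6400tq}\le2^{\lambda/2}\le\nu^{2/3}/q\le W\le2^\lambda\le2^N ,
\]
so the numerical hypotheses hold.

\begin{lemma}\label{lem:align}
Suppose $Q_1\le nK^2s^2$ on entry to a stage. In the array obtained after preparation, put $V_i\triangleq\sum_T|\pos_{d_i}(T)-\pos_{d_{i-1}}(T)|$. Then
\[
 \sum_{i=1}^WV_i\le(120q+23)\,nWs .
\]
\end{lemma}
\begin{proof}
Identify each list $x=\sum_{i=1}^Wx_id_{i-1}$ with its digits $0\le x_i<d_i/d_{i-1}$. The prefix $x|i$ then encodes $x\bmod d_i$. Adjacent lists differ by some $d_{i-1}$, so by Lemma~\ref{lem:link} their functions $F$ differ by at most $2$. Let $M_i(x,T)$ be the average of $F_y(T)$ over $y\equiv x\pmod{d_i}$. The $d_i$-chain containing list $x$ has $(s/d_i)M_i(x,T)$ keys below $T$. If the key $T$ lies in list $x$, it follows that
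\begin{equation}\label{eq:pos}
 \pos_{d_i}(T)=(x\bmod d_i)+sM_i(x,T).
\end{equation}
Call the pair $(T,i)$ \emph{bad} if $|M_i(x,T)-M_{i-1}(x,T)|>120q+2$ for this $x$. By~\eqref{eq:pos}, every other pair contributes at most $(120q+3)s$ to the sum.

To count bad pairs, choose a list $x$, an index $i$, and $T_0\in\{-s+1,\ldots,n-1\}$ uniformly and independently. Let $m_x\triangleq F_x(T_0+s)-F_x(T_0)$ count the keys of list $x$ in the window $[T_0,T_0+s)$. Preparation does not increase $Q_1$. By Lemma~\ref{lem:variance}(ii), both $\Var_xF_x(T_0)$ and $\Var_xF_x(T_0+s)$ have mean at most $8K^2$. Since $\E_xm_x\le1$ for every $T_0$, we get $\E m_x^2\le33K^2$.

Let $\mu_x$ give mass $\frac18$ to each of the smallest $\min\{m_x,N\}$ keys of list $x$ in the window. For $T_0\le T\le T_0+s$, we have
\[
 8\mu_x\bigl((-\infty,T)\bigr)=\min\{F_x(T)-F_x(T_0),N\}.
\]
The right side changes by at most $4$ between adjacent lists, so Proposition~\ref{prop:jumps} applies for each $T_0$. Moreover,
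\begin{equation}\label{eq:split}
 0\le F_x(T)-F_x(T_0)-8\mu_x\bigl((-\infty,T)\bigr)\le(m_x-N)_+ .
\end{equation}
Let $\mathcal E$ be the union of the following three events.
\begin{enumerate}[label=(\alph*)]
\item $|M_i(x,T_0)-M_{i-1}(x,T_0)|>1$. Martingale differences are orthogonal, so this has probability at most $8K^2/W$.
\item The jump in Proposition~\ref{prop:jumps} exceeds $15q$. This has probability at most $1/N$.
\item The average of $(m_y-N)_+$ over the extensions $y$ of $x|i$, or over those of $x|(i-1)$, exceeds $1$. By Markov's inequality this has probability at most $2\E m_x^2/N\le66K^2/N$.
\end{enumerate}
Thus $\Pr[\mathcal E]\le75K^{-6}$. Averaging~\eqref{eq:split} over the extensions of $x|i$ and of $x|(i-1)$ shows that, outside $\mathcal E$, no key $T$ of list $x$ in the window makes $(T,i)$ bad. Each key lies in exactly $s$ windows, and there are at most $2n\cdot s\cdot W$ triples $(T_0,x,i)$. The number of bad pairs is therefore at most
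\[
 2nW\,\E[m_x\mathbf 1_{\mathcal E}]\le2nW\sqrt{33K^2\cdot75K^{-6}}\le100\,nW/K^2 .
\]

A $d$-pass does not increase $Q_1$, so $\sum_T(\pos_d(T)-T)^2\le nK^2s^2$ for every $d$. Hence $\sum_{T,i}(\pos_{d_i}(T)-\pos_{d_{i-1}}(T))^2\le4nWK^2s^2$. By Cauchy--Schwarz, the bad pairs contribute at most $20nWs$.
\end{proof}

\subsection{Total Comparisons}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix any input. We first check that
\begin{equation}\label{eq:budget}
 Q_1\le nK^2s^2
\end{equation}
whenever the schedule reaches a scale $s$. For $s=n$ this follows from $Q_1\le n^3$. At the end of the stage at scale $s$, Lemma~\ref{lem:round} with $i=0$ gives $Q_1\le40\lambda ns^2\le4^tns^2=nK^2(s/2^t)^2$. This is~\eqref{eq:budget} for the next scale.

During preparation, \eqref{eq:budget} gives $\Delta_1\le nKs$. Each of its $2W+1$ guarded passes has $h\ge s$ and guard $K$. By Lemma~\ref{lem:guard}, they cost $O(nWt^2)$ in total.

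Next consider round $i-1$, for $1\le i\le W$. The earlier rounds of this stage use only multiples of $d_i$. So $\pos_{d_i}$ and $\pos_{d_{i-1}}$ are the same as just after preparation. At the start of the round, Lemma~\ref{lem:round} gives $\Delta_{d_i}\le ns\sqrt{40\lambda}$ if $i<W$, and $\Delta_{d_W}=0$ because the array is $s$-sorted. By the triangle inequality,
\[
 \Delta_{d_{i-1}}\le ns\sqrt{40\lambda}+V_i .
\]
This bound persists through the round, whose gaps are multiples of $d_{i-1}$. By Lemma~\ref{lem:guard}, each of its $32q$ guarded passes costs at most $O(n\log^2\lambda)+7V_i/(\lambda s)$. Using Lemma~\ref{lem:align} and $q\le\lambda$, all rounds together cost
\[
 32q\cdot O\bigl(nW\log^2\lambda+nWq/\lambda\bigr)=O(nWq\log^2\lambda).
\]

We have $W=O(\nu/q)$ and $t^2/q=O(t^3/\lambda)=O(\log^2\lambda)$. Hence a stage costs $O(n\nu\log^2\lambda)$, and there are $O(\nu/t)$ stages. By~\eqref{eq:budget} and Lemma~\ref{lem:guard}, the closing guarded pass costs $O(n\log^2(Ks))=O(n\nu^{4/3})$. It ends with gap $1$, so the output is sorted. The total cost is
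\[
 O\!\left(\frac{n\nu^2\log^2\lambda}{t}\right)
 =O\!\left(\frac{n\nu^2(\log\lambda)^{4/3}}{\lambda^{1/3}}\right).\qedhere
\]
\end{proof}

\section{Lipschitz Martingales Have Few Large Jumps}\label{sec:jumps}
We now prove Proposition~\ref{prop:jumps}. This section makes no reference to sorting. Assume the hypotheses of the proposition, and suppose that its conclusion fails. Set
\[
 L\triangleq N^5,\quad m\triangleq N^{26},\quad\Lambda\triangleq N^{11},\quad
 \alpha\triangleq N^{-4},\quad\theta\triangleq\frac1{16N^2},\quad\eta\triangleq\frac1{8N}.
\]
Let $D_0$ be the least power of two that is at least $BL$, and put $r_0\triangleq2\log D_0$. Then $r_0\le14\log B\le14N$, and so $Lm^{r_0}\le W/N^2$. Let $W'$ be the largest multiple of $Lm^{r_0}$ not exceeding $W$. If $i$ is restricted to $\{1,\ldots,W'\}$, a jump above $15\log B$ still has probability at least $N^{-1}-N^{-2}$.

For a fixed interval $I$, the masses $\mu_{x|i}(I)$ form a martingale with values in $[0,N]$. If such a martingale starts at a value at least $a\ge1$, its value $Y$ at a bounded stopping time satisfies $a\le\E Y\le a-1+N\Pr[Y\ge a-1]$. Hence
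\begin{equation}\label{eq:survive}
 \Pr[Y\ge a-1]\ge1/N .
\end{equation}

\subsection{Cells, Slots, and Escapes}
\heading{Cells.}
To each prefix $z$ whose length $|z|$ is a multiple of $L$ we attach a partition $\mathcal P(z)$ of the ground set into intervals, called \emph{cells}. Scan the ground set from the left. Repeatedly cut off a maximal interval of $\mu_z$-mass at most $\theta/2$, or a single point if that point alone is heavier. Two consecutive pieces have total mass above $\theta/2$, so there are at most $4N/\theta+1$ pieces. Let $\mathcal P(z)$ be the common refinement of this partition and the partitions attached to the shorter prefixes of $z$.

Thus the partitions become finer as the prefix grows, and every cell of $\mathcal P(z)$ with more than one point has $\mu_z$-mass at most $\theta/2$. Also $|\mathcal P(z)|\le(W+1)(4N/\theta+1)$, so $\ln(|\mathcal P(z)|+1)\le2N$.

\heading{Slots.}
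For $0\le r\le r_0$, a \emph{slot of level $r$} is a prefix $z$ whose length is a multiple of $Lm^r$ and is less than $W'$. Its \emph{endings} are the extensions of $z$ by $Lm^r$ coordinates. A random slot of level $r$ is drawn by choosing an admissible length uniformly and then a uniform prefix of that length. Each ending of a slot of level $r+1$ passes through $m$ consecutive slots of level $r$, which we call its \emph{subslots}.

\heading{Escapes.}
An \emph{escape of type $(D,a,b)$} in the slot $z$ consists of prefixes $x^0,\ldots,x^D$ and an interval $I$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The $x^j$ extend $z$ and have a common length, at most that of an ending. Consecutive ones are equal or adjacent.
\item $I\in\mathcal P(z')$ for some common prefix $z'$ of all the $x^j$ with $|z'|\ge|z|$.
\item $\mu_{x^0}(I)\ge a$ and $\mu_{x^D}(I)\le b$.
\end{enumerate}
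To \emph{complete} an escape, append the same uniformly random coordinates to every $x^j$ until they are endings. A distribution on escapes has \emph{congestion} at most $\Gamma$ if, for every $j$, the completed $x^j$ has a density $\rho_j$ with $\E\rho_j^2\le\Gamma$. Both the density and the expectation refer to the uniform measure on endings. A slot is \emph{$(D,a,b)$-good} if it has a distribution on escapes of type $(D,a,b)$ with congestion at most $\Lambda$.

\subsection{Large Jumps Produce Escapes}
\begin{lemma}\label{lem:start}
Put $a_0\triangleq r_0+2$. A random slot of level $0$ is $(D_0,a_0,\theta)$-good with probability at least $\frac1{2N^2}-\alpha$.
\end{lemma}
\begin{proof}
Fix a slot $z$ of level $0$ and let $x$ be a uniform ending. For $|z|\le i\le|z|+L$, form the probability vector $p_i$ from the numbers $\mu_{x|i}(I)/N$, $I\in\mathcal P(z)$, and one extra entry for the remaining mass. These vectors form a martingale. So the expected relative entropy of $p_i$ with respect to $p_{i-1}$ equals the expected decrease in Shannon entropy at step $i$. In natural units these decreases sum to at most $2N$. Pinsker's inequality now gives
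\[
 \sum_{i=|z|+1}^{|z|+L}\E\max_S\bigl|\mu_{x|i}(S)-\mu_{x|(i-1)}(S)\bigr|^2\le N^3=L/N^2 ,
\]
where $S$ ranges over unions of cells of $\mathcal P(z)$. Thus the expected fraction of steps at which the mass of some such union changes by more than $1$ is at most $N^{-2}$.

A half-line meets the ground set in a union of cells and at most one proper part of a cell. Since $15\log B\ge a_0+2$, any other large jump forces a cell with more than one point to have mass at least $a_0+1$, just before or just after the jump. In a random slot, some such cell therefore reaches mass $a_0+1$ with probability at least $N^{-1}-2N^{-2}\ge\frac1{2N}$.

Call an ending $x$ of $z$ \emph{heavy} if $\mu_x(I)\ge a_0$ for some $I\in\mathcal P(z)$ with more than one point. Applying~\eqref{eq:survive} from the first time that mass $a_0+1$ is reached, we see that a random ending of a random slot is heavy with probability at least $\frac1{2N^2}$. So, with probability at least $\frac1{2N^2}-\alpha$, a random slot has at least an $\alpha$ fraction of heavy endings. We show that every such slot $z$ is good.

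Draw independent uniform endings $x$ and $y$. Walk from $x$ to $y$ by treating the $L$ free coordinates in order. Spend $B$ steps on each, moving it one unit toward its value in $y$ unless it has already arrived. Pad the walk with copies of $y$ to length $D_0$. After $u$ steps on a coordinate, it can equal $v$ only if its value in $y$ is $v$ or its value in $x$ is $v\pm u$. The other coordinates are uniform and independent of it. Hence each point of the walk has density at most $3$.

If $x$ is heavy, let $I$ be the leftmost cell witnessing this. Then $\E_y\mu_y(I)=\mu_z(I)\le\theta/2$, so $\mu_y(I)\le\theta$ with probability at least $\frac12$. Condition on the event that $x$ is heavy and $\mu_y(I)\le\theta$, which has probability at least $\alpha/2$. This gives escapes of type $(D_0,a_0,\theta)$ whose densities are at most $6/\alpha$. Their congestion is at most $6/\alpha\le\Lambda$.
\end{proof}

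\subsection{Shortening an Escape}
The next lemma extends an escape until a chosen point on it no longer gives $I$ an intermediate mass.

\begin{lemma}\label{lem:settle}
Let $a>1$, $b>0$, and $0\le j_*\le D$. Consider a slot of level $r+1$ in which the expected fraction of $(D,a,b)$-good subslots is at least $\alpha$. This slot has a distribution on escapes of type $(D,a-1,4Nb)$, with congestion at most $\Lambda/4$, such that always
\[
 \mu_{x^{j_*}}(I)\notin(\theta,a).
\]
\end{lemma}
\begin{proof}
All probabilities are taken within the given slot. Along a uniform ending, let $z_k$ be the $k$-th subslot and let $g_k$ indicate that it is good. Put $g\triangleq\sum_{k=1}^m\E g_k\ge\alpha m$.

\heading{Mixing the subslots.}
Choose an index $k$ and a good value of $z_k$, giving each such pair probability $\Pr[z_k]/g$. Draw an escape from the distribution of that subslot, and complete it in the whole slot. The completed $x^j$ has density
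\[
 \rho_j=\frac1g\sum_kg_k\rho_{j,k}=\frac1g\sum_kg_k+\frac1g\sum_kg_k(\rho_{j,k}-1),
\]
where $\rho_{j,k}$ is the corresponding density in the subslot $z_k$. The terms $g_k(\rho_{j,k}-1)$ are martingale differences with second moments at most $\Lambda$. Therefore
\begin{equation}\label{eq:mix}
 \bigl(\E\rho_j^2\bigr)^{1/2}\le\frac{m+\sqrt{m\Lambda}}{\alpha m}\le\frac2\alpha .
\end{equation}

\heading{Few intervals linger.}
Let $y$ be an ending of a subslot. Say that $J$ \emph{lingers at $y$} if two conditions hold. First, $J\in\mathcal P(z')$ for some prefix $z'$ of $y$. Second, with probability at least $\eta$ over a uniform extension of $y$, the mass of $J$ lies in $(\theta,a)$ at every length from $|y|$ to the end of the slot.

Run the following marking process along a uniform ending, starting with nothing marked. After each coordinate, unmark every marked interval whose current mass is outside $(\theta,a)$. At the end of each subslot, after unmarking, look for an interval that lingers there and is disjoint from all marked intervals. If there is one, mark the first in a fixed order.

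Each marking survives to the end with conditional probability at least $\eta$. The intervals marked at the end are disjoint and have mass above $\theta$, so there are at most $N/\theta$ of them. The expected number of markings is thus at most $N/(\theta\eta)$, and unmarkings are no more numerous than markings. Let $E_k$ be the event that a marking or an unmarking occurs during the $k$-th subslot. Then
\begin{equation}\label{eq:marks}
 \sum_k\Pr[E_k]\le\frac{2N}{\theta\eta}=256N^4 .
\end{equation}

Now take an escape of type $(D,a,b)$ in a subslot $z_k$, completed in that subslot, and suppose that $I$ lingers at the completed $x^{j_*}$. We claim that $E_k$ holds along $x^0$ or along $x^{j_*}$. The intervals marked at $z_k$ are cells attached to prefixes of $z_k$. By property (ii) and refinement, $I$ is either contained in one of them or disjoint from all of them. In the first case, the containing interval reaches mass at least $a$ along $x^0$, so it is unmarked during the subslot. In the second case, $I$ is eligible for marking at the end of the subslot along $x^{j_*}$, so some interval is marked. This proves the claim.

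By Cauchy--Schwarz and the congestion bound in $z_k$, each of these two alternatives has probability at most $\sqrt{\Lambda\Pr[E_k\mid z_k]}$. So, under the mixture, the probability that $I$ lingers at the end of its subslot along $x^{j_*}$ is at most
\[
 \frac2g\sum_k\E\sqrt{\Lambda\Pr[E_k\mid z_k]}
 \le\frac{2\sqrt{\Lambda m\cdot256N^4}}{\alpha m}=32N^{-3/2}\le\eta .
\]
Here we used~\eqref{eq:marks} and $N\ge2^{16}$.

\heading{Stopping.}
Draw an escape from the mixture and reveal its completion one coordinate at a time. Stop as soon as the mass of $I$ along $x^{j_*}$ is outside $(\theta,a)$, possibly at once, or else at the end of the slot. If $I$ does not linger at the end of its subslot, the mass stays in $(\theta,a)$ throughout with conditional probability less than $\eta$. So the mass is still in $(\theta,a)$ at the stopping time with probability at most $2\eta=\frac1{4N}$.

Given the escape, the masses of $I$ along $x^0$ and $x^D$ are martingales in the appended coordinates. By~\eqref{eq:survive}, the first is at least $a-1$ at the stopping time with probability at least $1/N$. By Markov's inequality, the second exceeds $4Nb$ with probability at most $\frac1{4N}$. Thus, with probability at least $\frac1{2N}$, the stopped prefixes form an escape with all the required properties. Condition on this event.

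The event is determined at the stopping time, so the later coordinates remain uniform. Completing the new escape therefore gives the law of the old completed escape conditioned on the event. Each density grows by a factor of at most $2N$. By~\eqref{eq:mix}, the congestion is at most $(4N/\alpha)^2=16N^{10}\le\Lambda/4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jumps}]
Lemma~\ref{lem:settle} gives two ways to pass from one level to the next. In both, we assume that $a>1$ and that the expected fraction of good subslots is at least $\alpha$.

\heading{Halving.}
Suppose the good subslots have type $(D,a,\theta)$ with $D$ even, and take $j_*=D/2$. If the midpoint gives $I$ mass at most $\theta$, the first half of the new escape has type $(D/2,a-1,4N\theta)$. Otherwise the midpoint gives $I$ mass at least $a$, and the second half has this type. Conditioning on the likelier case multiplies the congestion by at most $4$. So the slot is $(D/2,a-1,4N\theta)$-good.

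\heading{Restoring the light end.}
Suppose the good subslots have type $(D,a,4N\theta)$, and take $j_*=D$. The last point of the new escape gives $I$ mass at most $16N^2\theta=1<a$. This mass is outside $(\theta,a)$, so it is at most $\theta$. The slot is therefore $(D,a-1,\theta)$-good.

\smallskip
Start from Lemma~\ref{lem:start} and alternate these two operations. Let $\gamma_r$ be the probability that a random slot of level $r$ is good for the type reached at that level. The expected fraction of good subslots in a random slot of level $r+1$ lies in $[0,1]$ and has mean $\gamma_r$. It is at least $\alpha$ with probability at least $\gamma_r-\alpha$. Hence $\gamma_{r+1}\ge\gamma_r-\alpha$, and
\[
 \gamma_{r_0}\ge\frac1{2N^2}-\frac{14N+1}{N^4}>0 .
\]
The type at level $r_0=2\log D_0$ is $(1,2,\theta)$. So there are equal or adjacent prefixes $x^0,x^1$ and an interval $I$ with $\mu_{x^0}(I)-\mu_{x^1}(I)\ge2-\theta>1$. However, averaging the Lipschitz hypothesis over common extensions gives $|\mu_{x^0}(I)-\mu_{x^1}(I)|\le1$. This contradiction proves the proposition.
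\end{proof}

\section{Constructing the Gap Sequence}\label{sec:construct}
It remains to find spread multipliers.

\heading{Construction algorithm.}
Draw $u_1,\ldots,u_{16q}$ independently and uniformly from $\{0,\ldots,n-1\}$. Test~\eqref{eq:spread} for every $\xi$, and draw again if any test fails. Then output the schedule of Section~\ref{sec:schedule}.

\begin{proof}[Proof of Theorem~\ref{thm:construct}]
Fix $\xi$, let $2^e$ be its reduced denominator, and put $\ell\triangleq\ell(\xi)$. For $0\le k<\ell$, the value of $\xi B^ku_j$ modulo $1$ depends only on the lowest $e-kq\ge1$ bits of $u_j$. Flipping the highest of these bits adds $\frac12$ and so negates the cosine. Examine the pairs $(k,j)$ in decreasing order of $k$, revealing bits only as they are needed. Each cosine is then nonpositive with conditional probability at least $\frac12$.

The count in~\eqref{eq:spread} therefore dominates a binomial variable with $16q\ell$ fair trials. By Hoeffding's inequality~\cite{hoeffding}, it is below $4q\ell$ with probability at most $\exp(-2q\ell)\le B^{-2\ell}$. At most $B^\ell$ frequencies have $\ell(\xi)=\ell$. So a draw fails with probability at most $\sum_{\ell\ge1}B^{-\ell}\le\frac12$. In particular, spread multipliers exist.

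Each frequency involves $16q\ell(\xi)=O(\log n)$ pairs. For each pair, the test asks whether $(n\xi)B^ku_j\bmod n$ lies in $[n/4,3n/4]$. One draw is thus checked in $O(n\log n)$ operations, and the expected number of draws is at most $2$. The schedule has $O(\log^2n)$ gaps, so writing it out is cheaper still. The analysis in Section~\ref{sec:analysis} applies to every spread list, so the output always satisfies Theorem~\ref{thm:main}.
\end{proof}

\section*{Declaration of AI use}
This paper, including its proofs, was written by a language model. It has not been checked by a human reader or by a proof assistant.

\end{document}
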